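\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\ve}{\varepsilon}
\newcommand{\bfe}{\mathbf e}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\stat}[2]{\par\medskip\noindent{\bf #1.} {\it #2}\par\medskip}

\begin{document}

\begin{center}
{\Large\bf Blow-up and Generic Global Existence\\[1mm]
for the Focusing Intermediate NLS Equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

{\bf AMS Subj. Class.:} 35Q55 (Primary) 35B44, 37K10 (Secondary)

\begin{abstract}
Large solutions of the focusing intermediate nonlinear Schr\"odinger equation on
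the line are studied. The position operator of the Lax flow is described in two
ways: by an ordinary differential equation which contains the derivative of the
trigonometric $r$-matrix over its period, and by a linear problem on a cylinder.
Solutions of mass at most $2\pi$ are shown to be global, and solutions which blow
up in finite time are constructed for every larger mass. Nevertheless a generic
solution is global, with no restriction on its size. The last result is also
proved for the rational degeneration, the Calogero--Moser derivative NLS equation.
\end{abstract}

\section{Introduction}

The intermediate nonlinear Schr\"odinger equation was derived in \cite{P} as a
model for envelopes of internal waves in a fluid of finite depth. Its focusing
version reads
\begin{equation}\label{eq}
iu_t+u_{xx}+2u\,D\Pi(|u|^2)=0,\qquad D=-i\partial_x,\qquad
\Pi=\frac1{1-e^{-D/\eta}},
\end{equation}
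where $x\in\RR$ and $1/(2\eta)$ is the depth. The mass $M=\int|u|^2dx$ is conserved.
A spectral transform was proposed in \cite{PG}, and bright multisolitons were
found in \cite{T}. Later the Cauchy problem was solved locally in time in $H^s$
for $s>1/2$ \cite{MP} and for $s>1/4$ \cite{CFL}. The last paper also gives a
Lax pair and deduces global existence for small mass.

Large solutions have been understood mainly at infinite depth, $\eta=0$. Then $\Pi$
is the Szeg\H o projector $\Pi_+$, and (\ref{eq}) is the Calogero--Moser
derivative NLS equation. In the Hardy class it has global solutions for
$M\le2\pi$ \cite{GL} and an explicit formula \cite{KLV}, modelled on G\'erard's
formula for the Benjamin--Ono equation \cite{G,GGM}. Blow-up was constructed in
\cite{KKK} and resolved into bubbles of mass $2\pi$ in \cite{KK}; see also \cite{TZ}.
These works use the explicit formula or the scaling and pseudo-conformal
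symmetries, which are lost for $\eta>0$. To our knowledge it has been open
whether a smooth solution can break down at finite depth, and, at any depth,
whether a typical large solution on the line is global. We answer both questions.

\stat{Theorem}{Let $\eta\ge0$.

{\rm(a)} If an $H^1$ solution blows up at a finite time $T$, then, weakly as $t\to T$,
$$|u(t,x)|^2dx\ \longrightarrow\ 2\pi\sum_{j=1}^n\delta_{a_j}+\nu ,$$
where $n\ge1$, the points $a_j$ are distinct, and the measure $\nu$ is nonzero and
has no atoms. In particular, all $H^1$ solutions with $M\le2\pi$ are global.

{\rm(b)} Let $\eta>0$. For every $M>2\pi$ there is a Schwartz datum of mass $M$ whose
solution blows up at a finite time $T$. If $M<4\pi$, it can be chosen so that
$\|u(t)\|_{L^\infty}\asymp(T-t)^{-1}$.

{\rm(c)} For all $s\ge1$ and $T_0>0$, the data whose solutions exist on $[-T_0,T_0]$
form an open dense subset of $H^s(\RR)$. Hence the data with global solutions form
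a dense $G_\delta$ subset.}

The proof follows the operator $X(t)$ obtained by transporting multiplication
by $x$ with the Lax flow. Blow-up occurs exactly when $X(t)$ acquires an
eigenvalue. We describe $X(t)$ in two ways. First, it solves a globally Lipschitz
differential equation, so it has a limit at the blow-up time. This gives (a).
Second, its eigenvectors are the solutions of a linear Cauchy--Riemann problem on
a cylinder, written in terms of the initial datum alone. Existence of such a
solution imposes three real conditions on two variables, the time and the
position. This gives (c). The solutions in (b) are explicit.

The kernel of $\Pi$ also appears in \cite{KLPST}. There a current algebra is realized by
automorphic functions on a strip, with the kernel $\coth\pi\eta x$ and the Fourier
weight $(1-e^{-\lambda/\eta})^{-1}$. Its central extension is given by the derivative
of the $r$-matrix over the period. The pole of $r$ does not depend on the period,
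so this derivative is regular. We observe that the same derivative is exactly the
term by which the formula $X(t)=x+2tL$ of infinite depth fails at finite depth.
We then absorb this term by moving the Fourier variable across the strip.

Several other ingredients are known. The operators $L_u$, $P_u$ below are the Lax
pair of \cite{CFL}, up to normalization. Identity (\ref{vir}) is the analogue for
$X(t)$ of an identity for eigenfunctions of the Lax operator in \cite{GL}.
The multisolitons are of the type studied in \cite{T}; what we add is the choice of
parameters which makes them singular. For $\eta=0$, part (a) is essentially
contained in \cite{GL,KK}. We do not claim that the generic solutions in (c) stay
bounded in $H^1$, nor that (c) holds inside the Hardy class at $\eta=0$.

\section{The Automorphic Kernels and the Lax Pair}

\subsection{The derivative over the period}

The scalar product of $L^2(\RR)$ is antilinear in the first argument. We write
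$u\gamma\bar u$ for the operator with the kernel $u(x)\gamma(x,y)\overline{u(y)}$.
A function $g$ of one variable stands here for the kernel $g(x-y)$.

The pole of the symbol $\Pi(\lambda)$ is taken as a principal value. Thus $\Pi$ is
the convolution with $\frac12\delta+\mathrm{p.v.}\,r$, where
$$r(x)=\frac{i\eta}2\coth\pi\eta x\quad(\eta>0),\qquad r(x)=\frac i{2\pi x}\quad(\eta=0).$$
The kernel of $\Pi-\Pi_+$ is bounded. Hence $u\Pi\bar u$ is a bounded self-adjoint
operator which depends continuously on $u\in H^1$.

The function $b(\lambda)=\lambda\Pi(\lambda)$ is Lipschitz. Since $\Pi(\lambda)$ depends
only on $\lambda/\eta$,
\begin{equation}\label{coc}
i[b(D),x]=b'(D)=\Pi-k,\qquad
k(x)=\eta\frac{\partial r}{\partial\eta}
=\frac{i\eta}2\Big(\coth\pi\eta x-\frac{\pi\eta x}{\sinh^2\pi\eta x}\Big).
\end{equation}
Up to a constant factor, $k$ is the value of the cocycle of \cite{KLPST} on two
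Cartan currents. It is smooth, odd and bounded, and $k'$ is a Schwartz function.
For $\eta=0$ we have $k=0$.

The substitution $u\mapsto\eta^{1/2}u(\eta^2t,\eta x)$ identifies all finite depths.
From now on $\eta=1$ or $\eta=0$.

\subsection{The continuation across the strip}

Let $\eta=1$. For $0<\beta<2\pi$ the operator $\Pi^\beta=\Pi(D+i\beta)$ is the
convolution with
\begin{equation}\label{rb}
\tfrac12\delta+\mathrm{p.v.}\,r^\beta,\qquad r^\beta(x)=\frac{ie^{\beta x}}{e^{2\pi x}-1}.
\end{equation}
We use this formula also for $\beta=0$ and $\beta=2\pi$, where $r^\beta=r\mp i/2$.
The kernels of $\Pi^\beta-\Pi_+$ are bounded uniformly in $\beta$. Put
$$L_u=D-u\Pi\bar u,\quad P_u=D^2-2uD\Pi\bar u,\qquad
L^\beta_u=D-u\Pi^\beta\bar u,\quad P^\beta_u=D^2-2uD\Pi^\beta\bar u .$$
Equation (\ref{eq}) says that $iu_t=P_uu$. We have $(L_u^\beta)^*=L_u^{2\pi-\beta}$ and
\begin{equation}\label{nb}
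P_u^\beta=P_u-2u\,n^\beta\bar u,\qquad n^\beta=-i\partial_x(r^\beta-r),\qquad n^0=n^{2\pi}=0 .
\end{equation}
Both $n^\beta$ and $\partial_\beta n^\beta$ are bounded and continuous on $[0,2\pi]\times\RR$.

Call a solution {\it smooth} if it is $C^\infty$ in time with values in every $H^m$.
For a smooth solution
\begin{equation}\label{lax}
i\partial_tL_u=[P_u,L_u],\qquad i\partial_tL^\beta_u=[P^\beta_u,L^\beta_u].
\end{equation}
Indeed, let $\rho=|u|^2$ and $V=b(D)\rho$. For $0<\beta<2\pi$ the Leibniz rule gives
$$[P^\beta_u,L^\beta_u]=u_{xx}\Pi^\beta\bar u-u\Pi^\beta\bar u_{xx}
+2u\big(D\Pi^\beta\rho\Pi^\beta-\Pi^\beta\rho\Pi^\beta D\big)\bar u .$$
The addition formula
$$\Pi(\lambda)\Pi(\mu)=\Pi(\lambda-\mu)\Pi(\mu)+\Pi(\lambda)\Pi(\mu-\lambda),$$
used with $\Im\lambda=\Im\mu=\beta$, turns the last bracket into $V\Pi^\beta-\Pi^\beta\bar V$.
Together with (\ref{eq}) this is the second relation in (\ref{lax}). The average of
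its limits at $\beta=0$ and $\beta=2\pi$ is the first one. For $\eta=0$ the same
computation applies directly to $\Pi_+$.

By Kato's theory \cite{Ka}, the equations $i\dot U=P_uU$ and $i\dot U^\beta=P^\beta_uU^\beta$
have invertible propagators, equal to $1$ at $t=0$, which preserve every $H^m$.
The operator $U$ is unitary. Writing $L_0=L_{u_0}$ and $L^\beta_0=L^\beta_{u_0}$, we get
\begin{equation}\label{conj}
u(t)=Uu_0,\qquad U^{-1}L_{u(t)}U=L_0,\qquad (U^\beta)^{-1}L^\beta_{u(t)}U^\beta=L^\beta_0 .
\end{equation}

We use the local theory of \cite{MP,CFL} in the following form. Each $u_0\in H^1$
has a maximal solution in $C((T_-,T_+);H^1)$. Its $H^1$ norm tends to infinity at
a finite end of this interval. If $u_0\in H^s$ with $s>1$, the solution stays in $H^s$.
If $u_{0,n}\to u_0$ in $H^1$, then on any compact subinterval of $(T_-,T_+)$ the
solutions $u_n$ exist for large $n$ and converge to $u$ uniformly in $H^1$.

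\section{The Position Operator and the Singularities}

\subsection{The operator equation}

Let $X$ be a self-adjoint operator with spectral resolution $E$, and let $\mu$ be
its spectral measure in the vector $u_0$. For a bounded continuous kernel $\gamma$
define $\Gamma_X[\gamma]$ by
\begin{equation}\label{Gam}
\langle f,\Gamma_X[\gamma]g\rangle=\iint\gamma(x,y)\,
\langle f,E(dx)u_0\rangle\,\langle u_0,E(dy)g\rangle .
\end{equation}
On the cyclic subspace of $u_0$, identified with $L^2(\mu)$, this is the integral
operator with the kernel $\gamma$. On the orthogonal complement it is zero. So its
Hilbert--Schmidt norm is $\|\gamma\|_{L^2(\mu\otimes\mu)}$. If $U$ is unitary and
$u=Uu_0$, then
\begin{equation}\label{cov}
\Gamma_{U^{-1}xU}[\gamma]=U^{-1}(u\gamma\bar u)U .
\end{equation}

The operator $\Gamma_X[\gamma]$ is continuous in the Hilbert--Schmidt norm when $X$
converges in the strong resolvent sense, $u_0$ converges in $L^2$, and $\gamma$
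converges boundedly and locally uniformly. Indeed, the spectral measures are then
tight and converge weakly. Hence both the matrix elements (\ref{Gam}) and the
Hilbert--Schmidt norms converge.

For the kernel $k$ there is also a Lipschitz bound. In Fourier harmonics
$$\Gamma_X[k]=\frac1{2\pi}\,\mathrm{p.v.}\!\int\frac{\widehat{k'}(\lambda)}{i\lambda}\,
|e^{i\lambda X}u_0\rangle\langle e^{i\lambda X}u_0|\,d\lambda .$$
The principal value converges in the Hilbert--Schmidt norm, because $\widehat{k'}$ is an
even Schwartz function and so the truncated kernels are uniformly bounded.
If $X-X'$ is bounded, then $\|e^{i\lambda X}-e^{i\lambda X'}\|\le|\lambda|\,\|X-X'\|$. Therefore
\begin{equation}\label{lip}
\|\Gamma_X[k]-\Gamma_{X'}[k]\|\le CM\|X-X'\| .
\end{equation}

The operator $x+2tD$ is essentially self-adjoint on the Schwartz space $\mathcal S$.
Let $u_0\in H^1$. We look for $X(t)=x+2tD+B(t)$, with $B(t)$ bounded and
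self-adjoint, such that
\begin{equation}\label{ode}
\dot X=2L_0+2\Gamma_X[k],\qquad X(0)=x .
\end{equation}
This means that $\dot B=-2u_0\Pi\bar u_0+2\Gamma_X[k]$ and $B(0)=0$. The right side is
continuous in $(t,B,u_0)$ and globally Lipschitz in $B$. So (\ref{ode}) has a solution
for all $t\in\RR$, determined by its value at any one time, and $B(t)$ is norm
continuous in $(t,u_0)$. Let $\mu_t$ be the spectral measure of $X(t)$ in the
vector $u_0$. It is weakly continuous in $(t,u_0)$.

Put $f=\arctan$ and $\gamma_f(x,y)=-ir(x-y)\big(f(x)-f(y)\big)$. This kernel is bounded
and continuous, and $\gamma_f(a,a)=f'(a)/2\pi$.

\stat{Proposition 1}{For $t\in(T_-,T_+)$ we have
\begin{equation}\label{dens}
|u(t,x)|^2dx=\mu_t,\qquad \|L_{u(t)}u(t)\|=\|L_0u_0\| .
\end{equation}
For these $t$, and also at a finite end $T_\pm$, the following holds in the sense of
forms on $H^1$:
\begin{equation}\label{comm}
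i[L_0,f(X(t))]=f'(X(t))-\Gamma_{X(t)}[\gamma_f].
\end{equation}}

Let first $u$ be any smooth solution. For $\phi\in\mathcal S$,
$$U^{-1}e^{i\ve x}U\phi-e^{i\ve x}\phi=i\int_0^tU^{-1}e^{i\ve x}
\Big(2\ve D+\ve^2-2u\big(b(D+\ve)-b(D)\big)\bar u\Big)U\phi\,dt' .$$
Divide by $i\ve$ and let $\ve\to0$. We find that $xU\phi\in L^2$ and
\begin{equation}\label{heis}
U^{-1}xU\phi=x\phi+2\int_0^tU^{-1}\big(D-ub'(D)\bar u\big)U\phi\,dt' .
\end{equation}
By (\ref{coc}), (\ref{conj}) and (\ref{cov}), the operator under the integral is
$L_0+\Gamma_{U^{-1}xU}[k]$. Since $\mathcal S$ is a core, $U^{-1}xU$ solves (\ref{ode})
and equals $X(t)$. Now (\ref{dens}) follows from (\ref{conj}). Relation (\ref{comm})
is the conjugate by $U$ of $i[L_u,f(x)]=f'(x)-u\gamma_f\bar u$. All three relations
extend to $H^1$ data by continuity in $u_0$, and (\ref{comm}) extends to $T_\pm$ by
continuity in $t$. The proposition is proved.

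In particular, two smooth solutions with the same datum have the same density.
They solve the same linear equation $iu_t+u_{xx}+2Vu=0$ with bounded $V$, and so
they coincide.

\subsection{The eigenvalues}

Let $t$ be as in (\ref{comm}) and let $X(t)w=aw$. Put $A=f(X(t))$, and denote the
right side of (\ref{comm}) by $C$. Then
$[e^{i\ve L_0},A]=\int_0^\ve e^{i\sigma L_0}Ce^{i(\ve-\sigma)L_0}d\sigma$.
The left side has zero expectation in $w$. Dividing by $\ve$ and letting $\ve\to0$,
we obtain $\langle w,Cw\rangle=0$. By (\ref{Gam}) this means
\begin{equation}\label{vir}
|\langle u_0,w\rangle|^2=2\pi\|w\|^2 .
\end{equation}
So no eigenvector is orthogonal to $u_0$. Consequently each eigenvalue of $X(t)$ is
simple and gives an atom of $\mu_t$ of mass exactly $2\pi$. By (\ref{dens}) there are
no eigenvalues for $t\in(T_-,T_+)$.

\stat{Proposition 2}{If $T$ is a finite end of $(T_-,T_+)$, then $X(T)$ has an
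eigenvalue, and $\mu_T$ is not purely atomic.}

Suppose that $\mu_T$ has no atoms. The measures $\mu_t$, for $t$ between $0$ and $T$,
form a weakly compact family without atoms. So for each $\ve>0$ there is $\ell>0$
such that all of them give mass at most $\ve$ to every interval of length $\ell$.
Summing the Gagliardo--Nirenberg inequality over such intervals, we get
$$\|u\|_{L^6}^6\le C\ve^2\big(\|u_x\|^2+\ell^{-2}M\big).$$
The operator $\Pi_+$ is bounded on $L^3$ and $\Pi-\Pi_+$ has a bounded kernel.
Hence (\ref{dens}) gives
$$\|u_x\|\le\|L_0u_0\|+\|u\Pi|u|^2\|\le\|L_0u_0\|+C\|u\|^3_{L^6}+CM^{3/2}.$$
For small $\ve$ these inequalities bound $u$ in $H^1$ up to the time $T$, a contradiction.

Suppose now that $\mu_T$ is purely atomic. Then $u_0=w_1+\dots+w_n$, where
$X(T)w_j=a_jw_j$, $w_j\neq0$ and the $a_j$ are distinct. The span $\cV$ of the $w_j$
is the cyclic subspace of $u_0$. By (\ref{comm}), $A=f(X(T))$ preserves $H^1$.
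Each $w_j$ is a polynomial in $A$ applied to $u_0$, so $\cV\subset H^1$.
Applying (\ref{comm}) to $w_j$ we find $(f(a_j)-A)L_0w_j\in\cV$. The component of
$L_0w_j$ orthogonal to $\cV$ therefore lies in the kernel of $X(T)-a_j$, which is
$\CC w_j$. So this component vanishes, and $L_0\cV\subset\cV$.

Let $Q$ be equal to $1$ on $\cV$ and to $-1$ on $\cV^\perp$. It fixes $u_0$ and commutes
with $L_0$ and $X(T)$. The finite-dimensional space $\cV$ lies in the domains of $D$
and of $x+2TD$, so $QX(t)Q-x-2tD$ is bounded for all $t$. Thus $QX(t)Q$ solves the
differential equation in (\ref{ode}) and agrees with $X(t)$ at $t=T$. By uniqueness
$QxQ=x$. This is impossible, because multiplication by $x$ has no eigenvectors.

Proposition 2 is proved. Together with (\ref{dens}) and (\ref{vir}) it gives part (a)
of the Theorem.

\section{The Singular Multisolitons}

In this section $\eta=1$.

\subsection{The solutions}

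Fix $c_1,\dots,c_N\in\CC\setminus0$ and numbers $p_j=\kappa_j+iv_j$ with $0<\kappa_j<\pi$
and distinct $v_j$. Put $\bfe=(1,\dots,1)^T$ and
$$f_j=c_je^{-p_jx+ip_j^2t},\qquad A_{jk}=\frac{f_j\bar f_k}{p_j+\bar p_k},\qquad
C_{jk}=\frac i{e^{i(p_j+\bar p_k)}-1}=\frac12\cot\frac{p_j+\bar p_k}2-\frac i2 .$$
The matrix $A$ is positive definite, and $C-C^*=-i\bfe\bfe^*$. Define
\begin{equation}\label{sol}
\tau=\det(A+C),\qquad \varphi=(A+C)^{-1}f,\qquad u=\bfe^*\varphi,\qquad
\sigma=\tau_x/\tau=-f^*\varphi .
\end{equation}
We have $if_t+f_{xx}=0$, $A_x=-ff^*$ and $iA_t+A_{xx}=-2ff_x^*$. Applying
$i\partial_t+\partial_x^2$ to $(A+C)\varphi=f$ gives the first of the relations
\begin{equation}\label{two}
iu_t+u_{xx}+2\sigma_xu=0,\qquad |u|^2=i(\sigma-\bar\sigma),
\end{equation}
which hold wherever $\tau\ne0$. The second follows from
$\sigma-\bar\sigma=\varphi^*(C-C^*)\varphi$.

The function $\tau$ is entire in $x$. For real $x$ and $y$,
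$$\tau(x+iy)=e^{-2iy\sum\kappa_j}\det\big(A(x)+C^y\big),\qquad
C^y_{jk}=e^{iy(p_j+\bar p_k)}C_{jk}.$$
Since $C^1=C^*$, we obtain the automorphic condition $\sigma(x+i)=\overline{\sigma(x)}$.
For $0<y<1$ and $w\in\CC^N\setminus0$,
$$w^*C^yw=\int_{-\infty}^\infty\frac{\big|\sum_j\bar w_je^{p_j\lambda}\big|^2}
{1-e^{2\pi(\lambda-iy)}}\,d\lambda .$$
This number is positive for $y=1/2$ and is not real for the other $y$. Hence $\tau$
has no zeros in the open strip $0<\Im x<1$.

The Cauchy determinants $\det C$ and $\det\big(1/(p_j+\bar p_k)\big)$ are nonzero.
They govern the limits $\Re x\to+\infty$ and $\Re x\to-\infty$ respectively. In the closed
strip, locally uniformly in $t$, the function $\sigma$ converges exponentially to $0$
and to $-2\sum\kappa_j$ at these two ends. On the real line $u$ decays exponentially
with all its derivatives.

Call a time $t$ {\it regular} if $\tau(\cdot,t)$ has no real zeros, and {\it singular}
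otherwise. The regular times form an open set. At a regular time
$|u(x)|^2=i\big(\sigma(x)-\sigma(x+i)\big)$, with $\sigma$ holomorphic in the closed strip.
The Fourier transform of the derivative of this relation gives $\sigma_x=b(D)|u|^2$.
Thus (\ref{two}) is equation (\ref{eq}), and $u$ is a Schwartz solution. Cauchy's
theorem gives $M=2\sum\kappa_j$.

All sufficiently negative times are regular. Otherwise there are real points
$(x_m,t_m)$ with $t_m\to-\infty$ and unit vectors $w^m$ in the kernel of $A+C$.
The imaginary part of $w^{m*}(A+C)w^m=0$ gives $\bfe^*w^m=0$. Its real part shows
that the numbers $\bar f_jw_j^m$ are bounded. We have $|f_j|=|c_j|e^{-\kappa_j(x+2v_jt)}$
with distinct $v_j$. So along a subsequence $w^m\to w$, and each $|f_j|$, with at most
one exception, tends to $0$ or to $\infty$.

Let $I$ be the set of indices with $f_j\to0$. Then $w$ has at most $|I|+1$ nonzero
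components, $\bfe^*w=0$, and $(Cw)_l=0$ for $l\in I$. The rational function
$\sum_kw_k/(ze^{i\bar p_k}-1)$ has at most $|I|+1$ poles. It vanishes at $z=0$, at
$z=\infty$ and at the $|I|$ points $z=e^{ip_l}$. Hence $w=0$, a contradiction.

\subsection{The choice of parameters}

Let $M>2\pi$. We make $w=(1,-1,0,\dots,0)^T$ a null vector of $A+C$ at $x=t=0$.
This requires
\begin{equation}\label{null}
c_j\Big(\frac{\bar c_1}{p_j+\bar p_1}-\frac{\bar c_2}{p_j+\bar p_2}\Big)=g_j,\qquad
g_j=C_{j2}-C_{j1}\ne0 .
\end{equation}
Take $K=M/2$ if $M<4\pi$, and $K=3\pi/2$ otherwise. Let $p_1=\kappa_1$ and
$p_2=K-\kappa_1+i$, with $\kappa_1$ close to $\pi$. Then $\Im g_1=\Im g_2=m\ne0$.
Write $c_1\bar c_2/(p_1+\bar p_2)=\xi-im$. The first two equations in (\ref{null}) become
$$|c_1|^2=2\kappa_1(\xi+\Re g_1),\qquad |c_2|^2=2\kappa_2(\xi-\Re g_2).$$
They have a solution with $c_1c_2\ne0$ as soon as some $\xi>\Re g_2$ satisfies
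$$|p_1+\bar p_2|^2(\xi^2+m^2)=4\kappa_1\kappa_2(\xi+\Re g_1)(\xi-\Re g_2).$$
At $\xi=\Re g_2$ the left side is the larger one. As $\kappa_1\to\pi$, we have
$\Re g_1\to+\infty$, while $g_2$ stays bounded and $\kappa_2\to K-\pi>0$. So at
$\xi=\Re g_2+1$ the right side is the larger one, and a root exists.

If $M<4\pi$ we take $N=2$. Otherwise we add $p_3,\dots,p_N$ so that $2\sum\kappa_j=M$,
avoiding the at most one value of $p_j$ at which the bracket in (\ref{null}) vanishes.
Then (\ref{null}) determines $c_j\neq0$ for $j\ge3$.

Thus $t=0$ is singular, and there is a first singular time $T\le0$. Let $\tau(a,T)=0$
with $a$ real. As $t\uparrow T$, the zeros of $\tau(\cdot,t)$ which tend to $a$ have
the form $\alpha_l-i\lambda_l$ with $\lambda_l>0$. By (\ref{two}), near $a$,
\begin{equation}\label{bub}
|u(t,x)|^2=\sum_l\frac{2\lambda_l}{(x-\alpha_l)^2+\lambda_l^2}+O(1).
\end{equation}
So the solution blows up at $T$. By part (a) the sum has only one term, that is,
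the zero of $\tau$ is simple.

For $N=2$ there is only one such point $a$, since $M<4\pi$. The null vector at $(a,T)$
is orthogonal to $\bfe$, so it is $w=(1,-1)^T$. In the basis $w/\sqrt2$, $\bfe/\sqrt2$,
$$A+C=\begin{pmatrix}h_1&h_2\\ \bar h_2&h_3-i\end{pmatrix},\qquad
\tau=h_1(h_3-i)-|h_2|^2,$$
where $h_1,h_3$ are real and $h_1=h_2=0$ at $(a,T)$. Simplicity of the zero gives
$\partial_xh_1=-\frac12|f^*w|^2\ne0$. The vectors $f$ and $f_x$ are linearly independent.
Hence so are
$$A_xw=-(f^*w)f,\qquad A_tw=-i(f^*w)f_x+i(f_x^*w)f .$$
Therefore $|h_2|\asymp|t-T|$ on the real curve $h_1=0$. The zero of $\tau(\cdot,t)$
differs from the point of this curve by $(1+o(1))|h_2|^2/\big((h_3-i)\partial_xh_1\big)$.
So $\lambda\asymp(T-t)^2$ in (\ref{bub}), and $\|u\|_{L^\infty}\asymp(T-t)^{-1}$.
After a shift of time this proves part (b).

\section{The Position Operator in Terms of a Problem on a Cylinder}

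In this section $\eta=1$.

\subsection{The linear problem}

In (\ref{ode}) the defect of the explicit formula was a derivative over the period.
For the continued Lax pair it is a derivative over $\beta$. Indeed, differentiating
the symbol $\lambda\Pi(\lambda+i\beta)$ we get
\begin{equation}\label{zc}
i[P^\beta_u,x]=2L^\beta_u-i\partial_\beta P_u^\beta .
\end{equation}
For $u_0\in H^1$, $t\in\RR$ and $0\le\beta\le2\pi$ define $R^\beta(t)$ by
$$\dot R^\beta=2i\,\Gamma_{X(t)}[n^\beta]\,R^\beta,\qquad R^\beta(0)=1 .$$
By (\ref{nb}) these operators are bounded, invertible and $C^1$ in $\beta$, and
$R^0=R^{2\pi}=1$. Both $R^\beta$ and $\partial_\beta R^\beta$ are norm continuous in
$(\beta,t,u_0)$.

\stat{Proposition 3}{Let $t$ belong to the closure of $(T_-,T_+)$ in $\RR$. Then $R^\beta$
and its inverse preserve the domain of $x+2tD$, and on this domain
\begin{equation}\label{int}
\partial_\beta R^\beta=X(t)R^\beta-R^\beta(x+2tL_0^\beta).
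\end{equation}}

For a smooth solution, (\ref{nb}) and (\ref{cov}) show that $R^\beta=U^{-1}U^\beta$.
For $0<\beta<2\pi$ the derivation of (\ref{heis}) applies to $U^\beta$ without changes.
Using (\ref{zc}), (\ref{conj}) and Duhamel's formula, we get on $\mathcal S$
$$(U^\beta)^{-1}xU^\beta=x+2tL^\beta_0-i\int_0^t(U^\beta)^{-1}(\partial_\beta P^\beta_u)U^\beta dt'
=x+2tL^\beta_0+(U^\beta)^{-1}\partial_\beta U^\beta .$$
Multiplication by $R^\beta$ from the left gives (\ref{int}). As an identity of forms on
$\mathcal S$, it extends by continuity to all $\beta$, $u_0$ and $t$ in question.
It says that $R^\beta$ has a bounded commutator with $x+2tD$, for which $\mathcal S$ is
a core. So $R^\beta$ preserves the domain, and its conjugates by $e^{i\lambda(x+2tD)}$ are
norm Lipschitz in $\lambda$. The conjugates of the inverse are then Lipschitz too,
so the inverse also preserves the domain. The proposition is proved.

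For $a\in\RR$ consider the problem
\begin{equation}\label{cyl}
\partial_\beta\chi^\beta=(x+2tL_0^\beta-a)\chi^\beta,\qquad \chi^0=\chi^{2\pi},
\end{equation}
where $\chi$, $\partial_\beta\chi$ and $(x+2tD)\chi$ are square integrable in $(x,\beta)$.
By (\ref{int}), the substitution $\omega^\beta=R^\beta\chi^\beta$ turns it into the periodic
problem $\partial_\beta\omega=(X(t)-a)\omega$. Expand $\omega$ in a Fourier series in $\beta$.
Since $X(t)$ is self-adjoint, only the zero harmonic survives. Hence
$\chi\mapsto\chi^0$ is an isomorphism from the space of solutions of (\ref{cyl}) onto the
kernel of $X(t)-a$.

\subsection{The generic data}

We use Smale's theorem \cite{S}: the critical values of a $C^\infty$ Fredholm map
between second countable Banach manifolds form a meagre set.

\stat{Lemma}{Let $\cF(z,u)$ be a $C^\infty$ map from an open subset of a product
$\mathcal Z\times\cX$ of separable real Banach spaces to a Banach space. Let $\Sigma$ be
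a set of its zeros at which $d\cF$ is onto and $d_z\cF$ is Fredholm of index $1$.
Suppose that $\dim\ker d_z\cF\ge2$ at all zeros of $\cF$. Then the projection of $\Sigma$
to $\cX$ is meagre.}

Indeed, near $\Sigma$ the zeros form a manifold. Its projection to $\cX$ is Fredholm of
index $1$, and the kernel of the differential is $\ker d_z\cF$. Hence all its points
are critical, and Smale's theorem applies.

Fix $s\ge1$ and $T_0>0$, and let $\cX=e^{-x^2}H^s(\RR)$. Put $\ve=1/(4T_0)$ and
$$\cH^m=(\cosh\ve x)^{-1}H^m(\RR\times\RR/2\pi\ZZ).$$
Let $u_0\in\cX$ and $0<|t|<2T_0$. After multiplication of $\chi$ by $e^{ix^2/4t}$,
problem (\ref{cyl}) becomes $\cD\chi=0$ in $H^1$ of the cylinder, where
$$\cD=\cD_0+2t\,v\Pi^\beta\bar v,\qquad \cD_0=\partial_\beta-2tD+a,\qquad v=e^{ix^2/4t}u_0 .$$

On the harmonic $e^{in\beta}$, the kernel of $\cD_0$ is spanned by $e^{(ia-n)x/2t}$.
Since $\ve<1/(2|t|)$, the map $\cD_0:\cH^1\to\cH^0$ is invertible on the sum of the
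harmonics with $n\neq0$. On the zero harmonic it is injective with one-dimensional
cokernel. The same decomposition shows the following. If $\chi/\cosh\ve x\in L^2$ and
$\cD_0\chi\in\cH^0$, then
\begin{equation}\label{asy}
\chi-e^{iax/2t}\big(c_+\vartheta(x)+c_-(1-\vartheta(x))\big)\in\cH^1
\end{equation}
for some constants $c_\pm$. Here $\vartheta$ is smooth, equal to $0$ for $x<-1$ and to $1$
for $x>1$. The function $v$ has Gaussian decay, so $v\Pi^\beta\bar v$ is compact from $\cH^1$
to $\cH^0$. Hence $\cD:\cH^1\to\cH^0$ has complex index $-1$, and all solutions
of (\ref{cyl}) correspond to elements of $\cH^1$.

Let $(J\chi)^\beta=\chi^{2\pi-\beta}$. The operator $J\cD$ is symmetric, because
$(L^\beta_v)^*=L_v^{2\pi-\beta}$. Define
$$\cF(\chi,t,a,\zeta;u_0)=\cD\chi+i\zeta J\chi\in\cH^0,\qquad
\chi\in\cH^1\setminus0,\quad \zeta\in\RR .$$
This map is smooth. At $\zeta=0$ its differential in $z=(\chi,t,a,\zeta)$ has real index
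$-2+3=1$. At every zero its kernel contains the directions $\chi$ and $i\chi$.

Let $\Sigma$ consist of the zeros with $\zeta=0$ for which $|t|\le T_0$ and $t$ is an end of
the lifespan of $u_0$. By Proposition 2, its projection to $\cX$ contains all data
whose solutions do not exist on $[-T_0,T_0]$. At a point of $\Sigma$ we have
\begin{equation}\label{three}
\ker\cD=\CC\chi,\qquad \langle v,\chi^0\rangle\ne0,\qquad
\langle J\chi,\chi\rangle=2\pi\|\chi^0\|^2>0 .
\end{equation}
The first two statements follow from (\ref{vir}) and subsection 5.1. The third holds
because $\langle\chi^{2\pi-\beta},\chi^\beta\rangle$ does not depend on $\beta$, by (\ref{cyl}).

\stat{Proposition 4}{The differential $d\cF$ is onto at each point of $\Sigma$.}

Its range is closed, since it contains the range of a Fredholm operator. Let the
functional $\Re\langle J\tilde\chi,\cdot\rangle$, with $\tilde\chi/\cosh\ve x\in L^2$, vanish on
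this range. Variations of $\chi$ give $\cD\tilde\chi=0$. So $\tilde\chi$ satisfies (\ref{asy})
with some constants $c_\pm$. Put $\psi^\beta=\Pi^\beta(\bar v\chi^\beta)$ and
$\tilde\psi^\beta=\Pi^\beta(\bar v\tilde\chi^\beta)$. Variations of $u_0$ by functions from
$C_c^\infty$ give
\begin{equation}\label{grad}
\int_0^{2\pi}\Big(\psi^\beta\,\overline{\tilde\chi^{2\pi-\beta}}
+\tilde\psi^\beta\,\overline{\chi^{2\pi-\beta}}\Big)d\beta=0\qquad\mbox{for almost all }x .
\end{equation}
The norms of $\psi^\beta$ and $\tilde\psi^\beta$ in $L^2(y,y+1)$ are bounded uniformly in
$\beta$ and $y$. Therefore (\ref{grad}) and (\ref{asy}) imply
\begin{equation}\label{small}
|c_\pm|\,\Big\|\int_0^{2\pi}\psi^\beta d\beta\Big\|_{L^1(y,y+1)}=O(e^{-\ve|y|}),\qquad y\to\pm\infty .
\end{equation}

On the other hand, $\bar v\chi^\beta$ is continuous in $\beta$ with values in
$e^{-x^2/2}L^2$. So by (\ref{rb}), as $x\to-\infty$,
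$$\psi^\beta(x)=-ie^{\beta x}G(\beta)+O(e^{-\pi|x|}),\qquad
G(\beta)=\int e^{-\beta x'}\,\overline{v(x')}\,\chi^\beta(x')\,dx' .$$
The error is measured in $L^2$ on unit intervals and is uniform in $\beta$. The function
$G$ is continuous, and hence
$$\int_0^{2\pi}\psi^\beta d\beta=-\frac i{|x|}\big(\langle v,\chi^0\rangle+o(1)\big).$$
As $x\to+\infty$, the end $\beta=2\pi$ gives in the same way
$\frac ix\big(\langle v,\chi^0\rangle+o(1)\big)$. By (\ref{three}) and (\ref{small}), $c_\pm=0$.

Thus $\tilde\chi\in\cH^1$, and $\tilde\chi=\theta\chi$ with $\theta\in\CC$ by (\ref{three}).
The variation of $\zeta$ gives $\Im\theta=0$. The variation of $a$ gives
$\Re\theta\cdot\langle J\chi,\chi\rangle=0$. So $\tilde\chi=0$, and the proposition is proved.

By the Lemma, the data whose solutions exist on $[-T_0,T_0]$ are dense in $\cX$, and
so in $H^s$. They form an open subset of $H^s$ by the local theory. Together with
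Baire's theorem this proves part (c) for $\eta>0$.

\section{The Rational Degeneration}

For $\eta=0$ the kernel $k$ vanishes, and (\ref{ode}) gives $X(t)=x+2tL_0$. This is the
operator which appears, in the Hardy class, in the explicit formula of \cite{KLV}.
The cylinder is no longer needed.

Let $I$ be a bounded open interval and let $\cX$ be the closure of $C_c^\infty(I)$ in $H^s$.
Suppose that $u_0\in\cX$, $t\ne0$ and $X(t)w=aw$. Put $v=e^{i(x-a)^2/4t}u_0$ and
$\phi=e^{i(x-a)^2/4t}w$. Then $D\phi=v\Pi_+(\bar v\phi)$. So $\phi$ is locally constant
outside $I$, and therefore $\phi\in H^1_0(I)$. Define
$$\cF(\phi,t,a,\zeta;u_0)=D\phi-v\Pi_+(\bar v\phi)+i\zeta\phi\in L^2(I),\qquad
\phi\in H^1_0(I)\setminus0,\quad t\neq0,\quad\zeta\in\RR .$$
The operator $D:H_0^1(I)\to L^2(I)$ has complex index $-1$, and the other terms are
compact. So the index and kernel conditions of the Lemma hold as before. We show
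that $d\cF$ is onto at every zero with $\zeta=0$.

Let $\Re\langle\tilde\phi,\cdot\rangle$ vanish on the range of $d\cF$. Put
$\psi=\Pi_+(\bar v\phi)$ and $\tilde\psi=\Pi_+(\bar v\tilde\phi)$. Variations of $\phi$, $u_0$
and $\zeta$ give, on $I$,
$$D\tilde\phi=v\tilde\psi,\qquad
\psi\,\overline{\tilde\phi}+\tilde\psi\,\overline\phi=0,\qquad
\Im\langle\tilde\phi,\phi\rangle=0 .$$
By the first two relations and $D\phi=v\psi$, the function $\Re(\phi\overline{\tilde\phi})$
is constant. It is zero, since $\phi$ vanishes at the ends of $I$. On an interval $I'$
where $\phi\ne0$ we therefore have $\tilde\phi=i\theta\phi$ with a real function $\theta$.
The second relation gives $\tilde\psi=i\theta\psi$ on $I'$, and then the first shows that
$\theta$ is constant.

The function $\tilde\psi-i\theta\psi$ belongs to the Hardy space and vanishes on $I'$, so it
vanishes identically. Hence $\tilde\phi-i\theta\phi$ is constant on $I$, and this constant
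is zero. The third relation now gives $\theta=0$, so $\tilde\phi=0$.

By the Lemma and Proposition 2, all data in $\cX$ outside a meagre set have global
solutions. The union of the spaces $\cX$ over all $I$ is dense in $H^s$. This proves
part (c) for $\eta=0$ and completes the proof of the Theorem.

\end{document}
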